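\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\PD}{\mathrm{PD}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ip}[1]{\mathopen{\langle}#1\mathclose{\rangle}}
\newtheorem*{thm*}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\title[Property (T) in dimension three]{Kazhdan's property (T) and the
zero-in-the-spectrum conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Ozawa showed that Kazhdan's property (T) is certified by a single equation in
the group algebra. We use this certificate to prove that a three-dimensional
Poincar\'e duality group has no nontrivial subgroup with property (T).
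The equation yields a spectral gap on square-summable $1$-cochains, and an
average over random Dirac strings shows that such a gap cannot occur in
dimension three. The same argument proves Gromov's zero-in-the-spectrum
conjecture for all three-dimensional Poincar\'e duality groups and for all
contractible $3$-manifolds of bounded geometry.
\end{abstract}
\maketitle

\section{Introduction}
A group $\Gamma$ is a \emph{$\PD_3$-group} if it is of type FP and
$H^k(\Gamma;\IZ\Gamma)$ is infinite cyclic for $k=3$ and zero otherwise.
These groups are the algebraic counterparts of closed aspherical $3$-manifolds.
Wall conjectured that they all come from manifolds, but the basic consequences
of geometrization are hard to obtain from duality alone.
In this paper, we settle two problems of this kind.

The first is whether a $\PD_3$-group can have Kazhdan's property (T)
(see \cite{bhv}). Fujiwara \cite{fujiwara} deduced from geometrization that a
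$3$-manifold group with property (T) is finite. The closest earlier result is
due to Rudd \cite{rudd}, who used the coboundary expansion theorem of
Bader and Sauer \cite{waist} to rule out property (T) for \emph{residually finite}
$\PD_3$-groups.

The second is Gromov's \emph{zero-in-the-spectrum conjecture}
(\cite{gromov,lott}, see also Chapter 12 in \cite{lueck}). It predicts that, on a
uniformly contractible manifold of bounded geometry, the Laplacian on
square-integrable forms is not invertible. Its version for groups predicts
that the unreduced cohomology $H^*(\Gamma;\ell^2\Gamma)$ is nonzero.
For manifolds, the conjecture is known for surfaces \cite{lott}, for universal
covers of closed $3$-manifolds by geometrization \cite{lott,lueck}, and under
large scale hypotheses such as finite asymptotic dimension \cite{yu}.
Farber and Weinberger \cite{fw} showed that in dimensions six and higher
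contractibility cannot be weakened to simple connectivity.

\begin{thm*}
Let $\Gamma$ be a $\PD_3$-group, and let $M$ be a complete connected Riemannian
$3$-manifold of bounded geometry such that $H_1(M;\IZ)=0$.
\begin{enumerate}[$(1)$]
\item Every subgroup of $\Gamma$ with property $\mathrm{(T)}$ is trivial.
\item One has $H^k(\Gamma;\ell^2\Gamma)\neq0$ for some $k\in\{1,2,3\}$.
\item Zero lies in the spectrum of the Laplacian on the square-integrable
differential forms on $M$.
\end{enumerate}
\end{thm*}

The proof rests on two ideas. The first is due to Ozawa \cite{ozawa}:
property (T), although it concerns all unitary representations, is witnessed
by a sum of squares with finitely many terms. He lifts this equation to a free
group in order to recover Shalom's theorem on finitely presented covers.
We evaluate the lifted equation on cochains that need not be cocycles, and
obtain a spectral gap in degree one. This requires neither finite quotients
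nor a finite presentation, which matters because neither is known to be
available for $\PD_3$-groups and their subgroups.

The second idea shows that this gap contradicts duality. If the
$\ell^2$-cohomology vanishes, then a point carries a magnetic monopole of finite
energy. Each ray from the point to infinity (a \emph{Dirac string}) gives a
unit section of the monopole's line bundle off the ray. We take the ray at
random and average these sections. The average vanishes only on a bounded set,
which is impossible for a monopole.

Here is an application. It was obtained in \cite{rudd} for residually finite
groups, and the argument below follows Kotschick \cite{kotschick}.

\begin{cor}
No $\PD_3$-group is the fundamental group of a compact K\"ahler manifold.
\end{cor}
\begin{proof}
Suppose that $\Gamma=\pi_1(X)$ is such a group. After passing to a double cover,
we may assume that $\Gamma$ is orientable. A K\"ahler group without
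property (T) has $H^2(\Gamma;\IR)\neq0$ by Reznikov's theorem \cite{reznikov}.
So Main Theorem and duality give $H^1(\Gamma;\IR)\neq0$, and $X$ carries a nonzero
holomorphic $1$-form $\alpha$. The class of $\alpha\wedge\bar\alpha$ is nonzero
on $X$, and hence $\alpha\cup\bar\alpha\neq0$ in $H^2(\Gamma;\mathbb C)$.
By duality, some product of three classes in $H^1(\Gamma;\mathbb C)$ is nonzero.
Thus the Albanese image of $X$ is not a curve, for otherwise all these classes
would be pulled back from a surface group. It follows that there are holomorphic
$1$-forms with $\alpha\wedge\beta\neq0$. Then
$\alpha\wedge\beta\wedge\bar\alpha\wedge\bar\beta$ represents a nonzero class on $X$
which comes from $H^4(\Gamma;\mathbb C)=0$, a contradiction.
\end{proof}

Part (1) is special to dimension three. Davis's reflection trick \cite{davis}
embeds every group that has a finite $2$-dimensional classifying space, and
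so some infinite Kazhdan groups, in the fundamental group of a closed aspherical
$4$-manifold. Our method does not decide whether the fundamental group of such a
manifold can itself have property (T), nor does it prove Gromov's conjecture in
dimension four.

\section{Preliminary}
In this section, we fix notation and state the results that will be quoted.
We refer to \cite{brown} for group cohomology and to \cite{lueck} for
$\ell^2$-invariants. Cohomology is always unreduced. The letter $C$ stands for
a constant which may change from line to line.

A \emph{complex} will mean a connected simplicial complex $Y$ whose vertices have
uniformly bounded degree. Cochains are alternating functions on oriented
simplices. We write $\ell^2C^k(Y)$ for the square-summable real $k$-cochains and
$H^k_{(2)}(Y)$ for their cohomology. Suppose that $Y$ is infinite and
$H^1_{(2)}(Y)=0$. Then every function $u$ on the vertices with $du\in\ell^2C^1(Y)$ is
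the sum of a constant and a square-summable function. In particular, $u$ is
bounded and has a limit at infinity. Moreover, $d$ is injective with closed range
on $\ell^2C^0(Y)$, so that the $1$-skeleton of $Y$ has positive Cheeger constant.

A Riemannian manifold has bounded geometry if its injectivity radius is bounded
below and its curvature tensor and all its covariant derivatives are bounded.
Such a manifold $M$ has a triangulation $Y$ by a complex \cite{attie} for which
$H^*_{(2)}(Y)$ is isomorphic to the $L^2$-de Rham cohomology of $M$ \cite{gks}.
The latter vanishes in all degrees if and only if zero is not in the spectrum of
the Laplacian on forms \cite{lott}.

Next, let $\Gamma$ be a $\PD_3$-group. It is finitely generated, torsion-free and
one-ended. It has a subgroup of index at most two which is an \emph{orientable}
$\PD_3$-group, that is, one which acts trivially on its third cohomology with
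group ring coefficients. If $\Gamma$ is orientable, then the cap product with
the fundamental class gives $H^k(\Gamma;V)\cong H_{3-k}(\Gamma;V)$ for every module $V$.

We compute cohomology on the full simplex with vertex set $\Gamma$, whose
oriented chain complex is a free resolution of $\IZ$. A cochain in
$C^k(\Gamma;\IZ\Gamma)$ is then an integer-valued cochain which is finitely
supported on each $\Gamma$-orbit of simplices. A cochain in
$C^k(\Gamma;\ell^2\Gamma)$ is a real cochain which is square-summable on each orbit.
The group acts on both by $(gc)(\sigma)=c(g^{-1}\sigma)$.
Assume that $\Gamma$ is orientable. Represent the fundamental class by a finite
$3$-chain $z$ whose boundary vanishes in the coinvariants, and put
\[
\textstyle\int m=\sum_{g\in\Gamma}m(gz),\qquad m\in C^3(\Gamma;\IZ\Gamma).
\]
By duality, $\int$ induces an isomorphism $H^3(\Gamma;\IZ\Gamma)\cong\IZ$.
The simplices of diameter at most $R$ in a left-invariant word metric form the
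Rips complex, on which $\Gamma$ acts freely and cocompactly. Since $\Gamma$ is of
type $\mathrm{FP}_2$, this complex has trivial first integral homology for
large $R$.

Finally, let $K$ be a group with a finite generating set $S$, and put
\[
\Delta=\frac1{2|S|}\sum_{s\in S}(1-s)^*(1-s)\in\IR[K].
\]
We shall use the following three theorems.

\begin{thm}[Ozawa \cite{ozawa}]\label{thm:sos}
If $K$ has property $\mathrm{(T)}$, then $\Delta^2-\kappa\Delta=\sum_{i=1}^n\xi_i^*\xi_i$
for some $\kappa>0$ and some $\xi_1,\ldots,\xi_n\in\IR[K]$.
\end{thm}

\begin{thm}[Benjamini--Schramm \cite{bs}]\label{thm:tree}
The infinite rooted binary tree admits a bi-Lipschitz embedding into every
infinite connected graph of bounded degree with positive Cheeger constant.
\end{thm}

\begin{thm}[Eckmann \cite{eckmann}]\label{thm:bass}
If $K$ has cohomological dimension at most two and $P$ is a finitely generated
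projective $\IZ K$-module, then the Hattori--Stallings rank of $P$ is
concentrated at the identity. Consequently, the von Neumann dimension of
$\ell^2K\otimes_KP$ equals $\dim_{\IQ}(\IQ\otimes_KP)$.
\end{thm}

\section{Proof of Main Theorem}
Let $K$ and $S$ be as above, and let $\pi$ be an orthogonal representation of $K$ on
a Hilbert space $H$. Every $c\in H^S$ extends uniquely to the free group $F_S$ by
the rule $c(xy)=c(x)+\pi(x)c(y)$. For a finite set $\mathcal R\subset\ker(F_S\to K)$,
we define
\[
d_0v=(\pi(s)v-v)_{s\in S}\in H^S\quad\mbox{and}\quad
d_1c=(c(r))_{r\in\mathcal R}\in H^{\mathcal R}.
\]
Note that $d_1d_0=0$. Estimates like the next one are known
(cf.\ \cite{bn,higher}). We derive it directly from Theorem~\ref{thm:sos}.

\begin{lem}\label{lem:gap}
If $K$ has property $\mathrm{(T)}$, then there are a finite set $\mathcal R$ and a
constant $C$ such that $\|c\|\le C(\|d_0^*c\|+\|d_1c\|)$ for all $\pi$ and all
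$c\in H^S$. In particular,
\[
\ker d_1=\operatorname{ran}d_0\quad\mbox{and}\quad
\ker d_0^*=\operatorname{ran}d_1^*.
\]
\end{lem}
\begin{proof}
Applying the trivial representation to the equation in Theorem~\ref{thm:sos},
we see that the coefficients of each $\xi_i$ sum to zero.
We view $\Delta$ in $\IR[F_S]$ and lift each $\xi_i$ to $\IR[F_S]$, keeping the
notation. The difference of the two sides now lies in the kernel of
$\IR[F_S]\to\IR[K]$. Hence
\begin{equation}\label{eq:lift}
\Delta^2-\kappa\Delta=\sum_i\xi_i^*\xi_i+\sum_jt_j(x_jr_j-x_j)
\end{equation}
for finitely many $t_j\in\IR$, $x_j\in F_S$ and $r_j\in\ker(F_S\to K)$.
Let $\mathcal R=\{r_j\}$.

Given $c$, define a linear functional on $\IR[F_S]$ by
$q(\xi)=-\frac12\sum_x\xi(x)\|c(x)\|^2$. Since $\|c(x^{-1}y)\|=\|c(x)-c(y)\|$, we have
$q(\xi^*\xi)=\|\sum_x\xi(x)c(x)\|^2$ whenever the coefficients of $\xi$ sum to zero.
This gives
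\[
q(\xi_i^*\xi_i)\geq0,\qquad q(\Delta)=\frac{\|c\|^2}{2|S|},\qquad
q(\Delta^2)=\frac{\|d_0^*c\|^2}{4|S|^2}.
\]
Also, $c(x_jr_j)-c(x_j)=\pi(x_j)c(r_j)$, and so
$|q(x_jr_j-x_j)|\le C\|c\|\|d_1c\|$. Applying $q$ to \eqref{eq:lift}, we obtain
\[
\|c\|^2\le C(\|d_0^*c\|^2+\|c\|\|d_1c\|).
\]
The estimate follows because $\|d_0^*c\|\le C\|c\|$. It implies that
$d_0d_0^*+d_1^*d_1$ is invertible. Thus $H^S$ is the orthogonal sum of
$\operatorname{ran}d_0$ and $\operatorname{ran}d_1^*$, which proves the last assertion.
\end{proof}

The following proposition is the obstruction to a gap in dimension three.
One should think of $F$ as the field of a monopole and of $dA+F$ as a random
Dirac string. The conclusion says that the string can be taken finite.

\begin{prop}\label{prop:string}
Let $Y$ be an infinite complex with $H_1(Y;\IZ)=0$ and $H^1_{(2)}(Y)=0$, and
let $F\in\ell^2C^2(Y)$. Suppose that there is a random real $1$-cochain $A$ such that
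\begin{enumerate}[$(a)$]
\item $dA+F$ is integer-valued almost surely;
\item the function $h(x,y)=\IE|A(x,y)|$ on the edges is square-summable.
\end{enumerate}
Then $dF=db$ for some finitely supported integer-valued $2$-cochain $b$.
\end{prop}
\begin{proof}
Fix a vertex $x_0$, and let $u(x)$ be the infimum of the sums of $h$ along edge
paths from $x_0$ to $x$. Since $|du|\le h$, the function $u$ is bounded.
So there are arbitrarily long simple paths from $x_0$ along which the sums of $h$
are uniformly bounded. By local finiteness, there is an infinite simple path
$x_0,x_1,\ldots$ such that
\[
\sum_{j\geq0}h(x_j,x_{j+1})<\infty.
\]
In particular, $\sum_jA(x_j,x_{j+1})$ converges absolutely almost surely.

Fix one cochain $A_0$ for which $dA_0+F$ is integer-valued, and put
$k(x,y)=e^{2\pi iA_0(x,y)}$. Almost surely $d(A-A_0)$ is integer-valued.
As $H_1(Y;\IZ)=0$, the sum of $A-A_0$ along any closed edge path is then an integer.
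We may therefore define a random function of modulus one on the vertices by
\[
\zeta(x)=\exp2\pi i\Bigl(\sum_{e\in\gamma_x}(A-A_0)(e)
 -\sum_{j\geq0}A(x_j,x_{j+1})\Bigr),
\]
where $\gamma_x$ is any edge path from $x_0$ to $x$. It satisfies
\begin{gather*}
k(x,y)\zeta(y)=e^{2\pi iA(x,y)}\zeta(x),\\
\zeta(x_n)\prod_{j<n}k(x_j,x_{j+1})=\exp\Bigl(-2\pi i\sum_{j\geq n}A(x_j,x_{j+1})\Bigr).
\end{gather*}
Let $\psi=\IE\zeta$. Since $k$ is not random, taking expectations gives
\begin{equation}\label{eq:psi}
|k(x,y)\psi(y)-\psi(x)|\le2\pi h(x,y)\quad\mbox{and}\quad\lim_{n}|\psi(x_n)|=1.
\end{equation}
The first relation implies that $d|\psi|$ is square-summable (this is Kato's
inequality). Hence $|\psi|$ has a limit at infinity, and by the second
relation the limit is $1$. Thus $|\psi|\geq1/2$ outside a finite set of vertices.

Put $w=\psi/|\psi|$ where $\psi\neq0$, and $w=1$ elsewhere. Choose a $1$-cochain $B$
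with values in $[-1/2,1/2]$ such that
\[
e^{2\pi iB(x,y)}=k(x,y)w(y)w(x)^{-1}.
\]
For all but finitely many edges, \eqref{eq:psi} yields
\[
4|B(x,y)|\le|k(x,y)w(y)-w(x)|\le8\pi h(x,y).
\]
So $B\in\ell^2C^1(Y)$. Modulo $\IZ$, the cochain $B-A_0$ is a coboundary.
Therefore $b=dB+F$ is integer-valued. Being square-summable, it is finitely
supported, and clearly $db=dF$.
\end{proof}

We construct the random strings from random paths, as is done for flows of
finite energy in the theory of transient networks \cite{lp}.

\begin{proof}[Proof of Main Theorem]
We prove (2) and (3) first, and then deduce (1) from (2).

\medskip\noindent\emph{Part} (2).
By Shapiro's lemma, passing to a subgroup of finite index does not change
$H^*(\Gamma;\ell^2\Gamma)$. So we may assume that $\Gamma$ is orientable.
Suppose that $H^k(\Gamma;\ell^2\Gamma)=0$ for $k=1,2,3$.
Let $Y$ be a Rips complex which contains the support of $z$ and satisfies
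$H_1(Y;\IZ)=0$. Every closed $1$-cochain on $Y$ is of the form $du$. If it is
square-summable, then $du$ is a cocycle in $C^1(\Gamma;\ell^2\Gamma)$.
Hence $H^1_{(2)}(Y)=0$, and in particular $\Gamma$ is not amenable.

Choose a cocycle $m\in C^3(\Gamma;\IZ\Gamma)$ with $\int m=1$, and write $m=dF$
with $F\in C^2(\Gamma;\ell^2\Gamma)$. Let $T$ be a finite symmetric generating set
of $\Gamma$. For $s\in T$, orientability gives $a_s\in C^2(\Gamma;\IZ\Gamma)$ with
$da_s=m-sm$. The cochain $a_s-F+sF$ is closed, so there is
$A_s\in C^1(\Gamma;\ell^2\Gamma)$ such that
\begin{equation}\label{eq:step}
dA_s+F-sF=a_s.
\end{equation}
From now on we restrict all cochains to $Y$. Let $s_1,s_2,\ldots$ be independent and
uniformly distributed in $T$, and put $g_n=s_1\cdots s_n$. The group $\Gamma$ acts
on the square-summable functions on the unoriented edges of $Y$ by a multiple of
the regular representation. By Kesten's theorem, the operator $Q$ which
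averages over $T$ in this representation has norm less than one. Thus
\[
\IE\sum_{n\geq0}|g_nA_{s_{n+1}}|
 =\sum_{n\geq0}Q^n\Bigl(\frac1{|T|}\sum_{s\in T}|A_s|\Bigr)
\]
is square-summable. It follows that $A=\sum_ng_nA_{s_{n+1}}$ converges on every
edge almost surely and satisfies condition $(b)$.
By \eqref{eq:step}, the cochain
\[
d\sum_{n<N}g_nA_{s_{n+1}}+F-g_NF
\]
is integer-valued for every $N$. The random walk is transient, so $g_NF\to0$
pointwise almost surely. This verifies $(a)$.
Proposition~\ref{prop:string} now gives a finitely supported $b$ such that $m=db$
on $Y$. But $\partial z$ vanishes in the coinvariants, and hence
$\int m=\sum_gb(g\partial z)=0$, a contradiction.

\medskip\noindent\emph{Part} (3).
If $M$ is compact, the constant functions lie in the kernel of the Laplacian.
Suppose that $M$ is not compact and that zero is not in the spectrum. Let $Y$ be a
triangulation as in Section 2, so that $H^*_{(2)}(Y)=0$. Since $H_1(M;\IZ)=0$,
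we may orient $M$. For a tetrahedron $\tau$, let $m_\tau$ be the $3$-cochain
which is $1$ on $\tau$, positively oriented, and $0$ on the other tetrahedra.

The operator $D=dd^*+d^*d$ on $\bigoplus_k\ell^2C^k(Y)$ is invertible, and
$G=d^*D^{-1}$ satisfies $dG+Gd=1$. Choose $\epsilon>0$ such that
$\theta=\|1-\epsilon D\|<1$. Then $G=\epsilon\sum_kd^*(1-\epsilon D)^k$, where the
$k$-th term has norm at most $C\theta^k$ and enlarges supports by a distance at most
$C(k+1)$. Let $1_\sigma$ denote the unit cochain on an oriented triangle $\sigma$.
The $k$-th term of $G1_\sigma$ and the $l$-th term of $G1_{\sigma'}$ have disjoint
supports unless $\dist(\sigma,\sigma')\le C(k+l+2)$.
This gives the estimate of Combes--Thomas type (cf.\ \cite{ct})
\begin{equation}\label{eq:ct}
\ip{|G1_\sigma|,|G1_{\sigma'}|}\le C\rho^{\dist(\sigma,\sigma')}
\end{equation}
for some $\rho<1$.

The dual graph of $Y$ has bounded degree and is quasi-isometric to the
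$1$-skeleton, so it has positive Cheeger constant. Embed the rooted binary tree
in it by Theorem~\ref{thm:tree}. An edge $t$ of the tree, directed away from the
root, joins two tetrahedra $\tau$ and $\tau'$ at uniformly bounded distance.
Let $a_t$ be the signed sum of the cochains $1_\sigma$ over the triangles crossed by
a shortest dual path from $\tau$ to $\tau'$, with signs such that
$da_t=m_\tau-m_{\tau'}$. Then $A_t=Ga_t$ satisfies
\begin{equation}\label{eq:edge}
dA_t+Gm_\tau-Gm_{\tau'}=a_t.
\end{equation}
By \eqref{eq:ct} and the bi-Lipschitz property, after increasing $\rho<1$ we have
$\ip{|A_t|,|A_{t'}|}\le C\rho^{\dist(t,t')}$, where the distance is now measured
in the tree.

Let $r$ and $r'$ be independent uniformly distributed rays from the root $o$,
and let $N$ be the number of edges which they share. Then
\[
\Bigl\|\IE\sum_{t\in r}|A_t|\Bigr\|^2
 \le C\,\IE\sum_{t\in r,\;t'\in r'}\rho^{\dist(t,t')}
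 \le C\,\IE(N+1)<\infty.
\]
So $A=\sum_{t\in r}A_t$ converges on every edge almost surely and satisfies $(b)$.
Put $F=Gm_o$, so that $dF=m_o$. For each triangle $\sigma$, the value
$(Gm_\tau)(\sigma)=\ip{m_\tau,G^*1_\sigma}$ tends to zero as $\tau\to\infty$.
Summing \eqref{eq:edge} along $r$ therefore gives $(a)$.
By Proposition~\ref{prop:string}, we have $m_o=db$ with $b$ finitely supported.
This is absurd, since the sum of $db$ over all positively oriented tetrahedra
is zero.

\medskip\noindent\emph{Part} (1).
Suppose that $K\subset\Gamma$ is a nontrivial subgroup with property (T).
It is finitely generated and, being torsion-free, infinite. Property (T) passes to
subgroups of finite index, so we may assume that $\Gamma$ is orientable.
We apply Lemma~\ref{lem:gap} to the regular representation of $K$.
The operators $d_0^*$ and $d_1^*$ are the boundary maps of the $\ell^2$-chain
complex of the Cayley graph of $K$, with discs attached along the translates of the
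loops in $\mathcal R$. Moreover, $d_0$ is bounded below because $K$ is not amenable,
and so $d_0^*$ is onto. Thus
\begin{equation}\label{eq:van}
H^1(K;\ell^2K)=H_1(K;\ell^2K)=H_0(K;\ell^2K)=0.
\end{equation}
If $K$ has finite index, then it is an orientable $\PD_3$-group. By duality,
\eqref{eq:van} contradicts (2). So we assume that $K$ has infinite index.

We claim that $H_2(K;\ell^2K)=0$. Let $W$ be the $\Gamma$-module of real functions
on $\Gamma$ which are square-summable on each coset $xK$, and let $V\subset W$
consist of those supported on finitely many cosets. These are the modules
coinduced and induced from $\ell^2K$. Shapiro's lemma and duality give
\[
H^1(\Gamma;W)=H^1(K;\ell^2K)=0\quad\mbox{and}\quad
H_2(K;\ell^2K)\cong H^1(\Gamma;V).
\]
So a cocycle with values in $V$ has the form $g\mapsto gf-f$ with $f\in W$, and
it suffices to show that $f\in V$. Consider the Cayley graph of $\Gamma$ with
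edges $\{x,sx\}$, $s\in T$, on which $K$ acts from the right. There is a nonempty
finite union $E$ of cosets such that $f$ is constant on each component of the
complement of $E$. Every component is adjacent to $E$, so the components fall into
finitely many $K$-orbits. In particular, the finite components are contained in
finitely many cosets. Let $U$ be an infinite component. Since $\Gamma$ is one-ended
and $E$ is infinite, $U$ has infinitely many vertices adjacent to $E$. They lie in
finitely many cosets, on each of which $f$ is square-summable. Hence $f=0$ on $U$,
and the claim follows.

By Strebel's theorem \cite{strebel}, the infinite index subgroup $K$ has
cohomological dimension at most two. So there is an exact sequence
\[
0\to P\to(\IZ K)^S\to\IZ K\to\IZ\to0
\]
in which $P$, the module of cycles of the Cayley graph, is projective. By
\eqref{eq:van} and the claim, the sequence
\begin{equation}\label{eq:exact}
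0\to\ell^2K\otimes_KP\to(\ell^2K)^S\to\ell^2K\to0
\end{equation}
is exact. We next show that $P$ is finitely generated, in the spirit of \cite{jl}.
Let $P_0\subset P$ be the submodule generated by the loops in $\mathcal R$.
Since $\ker d_0^*=\operatorname{ran}d_1^*$ and \eqref{eq:exact} is exact,
$\ell^2K\otimes_KP$ is spanned by the elements $v\otimes p$ with $p\in P_0$.
Realize $P$ as a direct summand of a free module. All but finitely many of the
coordinate maps $P\to\IZ K$ vanish on $P_0$. Such a map induces zero on
$\ell^2K\otimes_KP$, and is therefore zero because $\IZ K\subset\ell^2K$.
Thus $P$ is a direct summand of a free module of finite rank.

By \eqref{eq:exact}, the von Neumann dimension of $\ell^2K\otimes_KP$ is $|S|-1$.
On the other hand, the cokernel of $\IQ\otimes_KP\to\IQ^S$ is $H_1(K;\IQ)$, which
vanishes by property (T). Hence $\dim_{\IQ}(\IQ\otimes_KP)\geq|S|$.
This contradicts Theorem~\ref{thm:bass}.
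\end{proof}

We close with the model case, which shows how little room there is in
condition $(b)$ of Proposition~\ref{prop:string}.

\begin{exam}
Let $M$ be the real hyperbolic $3$-space, with polar coordinates
$(r,\vartheta,\varphi)$ about a point $o$. The field of a monopole at $o$ is
$F=(4\pi)^{-1}\sin\vartheta\,d\vartheta\wedge d\varphi$. Its norm is
$(4\pi\sinh^2r)^{-1}$, which is square-integrable near infinity. For
\[
A=\frac{1+\cos\vartheta}{4\pi}\,d\varphi,
\]
the current $dA+F$ is the integration current, up to sign, along the ray
$\vartheta=0$. We have $|A|=\cot(\vartheta/2)/(4\pi\sinh r)$. If the ray is chosen
uniformly at random, then
\[
\IE|A|=\frac1{4\pi\sinh r}\cdot\frac12\int_0^\pi
 \cot\frac{\vartheta}{2}\,\sin\vartheta\,d\vartheta=\frac1{8\sinh r}.
\]
Near infinity, this function is in $L^p$ for every $p>2$, but not for $p=2$.
Accordingly, the Laplacian of $M$ has a gap on functions and there is no nonzero
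square-integrable harmonic form, and yet zero lies in the spectrum on $1$-forms.
\end{exam}

\end{document}
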